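# Curves of large regularity have long secant lines: the Gruson–Lazarsfeld–Peskine conjecture in its optimal range

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^r$ be a nondegenerate integral curve of degree $d$, possibly singular, over an algebraically closed field of any characteristic. Suppose that $r=3$ and $n\ge 2d/3$, or that $r\ge4$ and $n\ge (d-r+4)/2$. We prove that $X$ is $n$-regular if and only if it has no $(n+1)$-secant line. Both thresholds are sharp.

## 1. Introduction

Let $K$ be an algebraically closed field, and let $X\subset \mathbb P^r$, $r\ge3$, be a nondegenerate integral curve of degree $d$. Recall that $X$ is *$n$-regular* if $H^i(\mathcal I_X(n-i))=0$ for all $i\geq 1$. An *$s$-secant line* is a line meeting $X$ in a scheme of length at least $s$. Let $\ell(X)$ be the largest such $s$. Since the ideal of an $n$-regular curve is generated in degrees $\le n$, we have $\operatorname{reg}X\ge \ell(X)$.

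### Previous results

Gruson, Lazarsfeld and Peskine [GLP] proved that $X$ is $(d-r+2)$-regular. They also proved that, for $d>r+1$, it fails to be $(d-r+1)$-regular only if it has a $(d-r+2)$-secant line. They conjectured that the equivalence
$$X\text{ is not }n\text{-regular}\iff X\text{ has an }(n+1)\text{-secant line}\tag{$*$}$$
persists down to $n$ about two thirds of the degree, namely for $n\ge 2d/3$ in $\mathbb P^3$.

D'Almeida [DA] proved the next case, $n=d-3$, for smooth complex space curves, with exceptions in small degree. (The conjecture and d'Almeida's theorem are paraphrased from memory. No proof below depends on their wording.)

In related work, Noma [No] improved the regularity bound in terms of the genus. Mukai [Mu] gave criteria for a smooth space curve without $(n+1)$-secant lines to be cut out by surfaces of degree $n$. To our knowledge, outside special classes of curves, $(*)$ was known only for the top few values of $n$.

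More is known for a nondegenerate finite scheme $\Gamma\subset\mathbb P^c$ of length $d$. Lee, Park and Woo [LPW] proved that $\operatorname{reg}\Gamma=\ell(\Gamma)$ when $\operatorname{reg}\Gamma\ge (d-c+5)/2$. Lee and Park [LP] generalized this. Their key idea is that large regularity forces a *regularity preserving hyperplane*, which they find by comparing residual schemes with a count of lengths. We show that curves of large regularity also have such a hyperplane.

### New results

Put
$$\nu=\begin{cases}2d/3,& r=3,\\ (d-r+4)/2,& r\ge4.\end{cases}$$

**Theorem 1.** *For every integer $n\ge\nu$, the following are equivalent.*

* (a) *$X$ is $n$-regular.*
* (b) *The homogeneous ideal of $X$ is generated in degrees $\le n$.*
* (c) *Every hyperplane section of $X$ is $n$-regular.*
* (d) *$X$ has no $(n+1)$-secant line.*

*In particular, $\ell(X)\le\operatorname{reg}X\le\max\{\lceil\nu\rceil,\ell(X)\}$.*

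**Theorem 2.** *Let $n=\lceil\nu\rceil-1$. In each of the following cases there is a smooth nondegenerate rational curve of degree $d$ in $\mathbb P^r$ that is not $n$-regular and has no $(n+1)$-secant line:*

* *$r=3$, $d\ge7$ and $\operatorname{char}K=0$;*
* *$r=4$ and $d\ge7$;*
* *$r\ge5$ and $d\ge r+1$.*

Thus the two-thirds threshold is correct in $\mathbb P^3$, and it improves to one half in all higher dimensions. We do not use the results of [GLP]. Since $\lceil\nu\rceil$ and $\ell(X)$ are at most $d-r+2$, their regularity bound is a corollary.

### Outline

If $X$ is not $n$-regular, then neither is some finite subscheme of length at most about $nd/2$. We take a minimal such subscheme $\Gamma$. Duality makes the increments of its Hilbert function large in the top degrees. Residuation with respect to a plane shows that they stay large in the middle degrees. A length count and Bézout's theorem then force $\Gamma$ into a hyperplane, and from there onto a line.

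### Notation and standard facts

Let $S=K[x_0,\dots,x_r]$. For a subscheme $Y$ with saturated ideal $I_Y$, put $h_Y(i)=\dim (S/I_Y)_i$. Write $\Delta f(i)=f(i)-f(i-1)$.

A finite scheme $\Gamma$ is *$m$-normal* if $h_\Gamma(m)$ equals its length, or equivalently if it is $(m+1)$-regular. Subschemes of an $m$-normal finite scheme are $m$-normal. If a linear form $z$ vanishes at no point of $\Gamma$, then $c_i=\Delta h_\Gamma(i)$ is the Hilbert function of $S/(I_\Gamma,z)$.

We use two classical theorems, valid in every characteristic.

**Macaulay** [BH, 4.2.10]. The Hilbert function $(c_i)$ of a standard graded algebra satisfies $c_{p+1}\le c_p^{\langle p\rangle}$ for $p\geq1$. We need only the values
$$c^{\langle p\rangle}=c\quad (c\le p),\qquad c^{\langle p\rangle}=c+1\quad(p+1\le c\le 2p).$$

**Gotzmann** [BH, 4.3.3]. Suppose that a homogeneous ideal is generated in degrees $\le p$ and that its quotient attains Macaulay's bound from degree $p$ to $p+1$. Then the bound is attained in all later degrees.

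Such an ideal is moreover $p$-regular. Indeed, the lexicographic ideal with the same Hilbert function is generated in degrees $\le p$. It is therefore $p$-regular [EK], and its graded Betti numbers bound those of the given ideal [Pa].

## 2. Finite schemes

Call a finite scheme *$m$-critical* if it is not $m$-normal but all its proper subschemes are. Every finite scheme that is not $m$-normal contains an $m$-critical one.

For a finite scheme $\Gamma\subset\mathbb P^r$ of length $\gamma$, fix $z$ as above and put
$$A=H^0(\mathcal O_\Gamma),\qquad F_i=\{(f/z^i)|_\Gamma: f\in S_i\}\subset A,\qquad h=h_\Gamma,\qquad c_i=\Delta h(i).$$
Then $F_i\subset F_{i+1}$, $F_iF_j=F_{i+j}$ and $\dim F_i=h(i)$.

The first lemma is a form of Cayley–Bacharach duality; compare [GKR].

**Lemma 3.** *Let $\Gamma$ be $m$-critical.*

1. *There is $\lambda\in A^*$ with kernel $F_m$ such that the form $(a,b)\mapsto\lambda(ab)$ is nondegenerate. For this form, $F_m^\perp=K\cdot1$.*
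2. *$h(m)=\gamma-1$ and $F_{m+1}=A$.*
3. *For $0\le j\le m$ we have $h(j)+h(m-j)\le\gamma$. Equivalently,*
$$c_{m-j+1}+\dots+c_m\ge h(j)-1 .$$

*Proof.* Let $\lambda\neq0$ be any functional vanishing on $F_m$. The radical of its bilinear form is an ideal of $A$ killed by $\lambda$. If it were nonzero, it would define a proper subscheme that is not $m$-normal. So every such $\lambda$ gives a nondegenerate form.

Over an algebraically closed field, every pencil of forms has a degenerate member. Hence $F_m$ has codimension one, and (1) follows.

If $F_{m+1}=F_m$, then $F_i=F_m$ for all $i\ge m$, which is false for large $i$. This proves (2). Finally, $F_j$ and $F_{m-j}$ are orthogonal, which gives (3). ∎

The next lemma produces a plane. It is in the spirit of [BGM].

**Lemma 4.** *Let $\Gamma$ be a finite scheme. Suppose that $c_p\le2p$ and $c_{p+1}>c_p$ for some $p\ge1$. Then there is a plane, with ideal $P$, such that $e(i)=\dim\big((P+I_\Gamma)/I_\Gamma\big)_i$ satisfies*
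$$\Delta e(i)\le c_i-i-1\quad(0\le i\le p),\qquad \Delta e(i)\le c_p-p-1\quad (i\ge p).$$

*Proof.* By Macaulay's theorem, $c_p=p+1+a$ with $0\le a<p$, and $c_{p+1}=c_p+1$.

Let $J$ be the ideal generated by $(I_\Gamma)_{\le p}$, and let $\bar J$ be its image in $\bar S=S/(z)$. Then $\dim(\bar S/\bar J)_i=c_i$ for $i\le p$, and
$$c_{p+1}\le \dim(\bar S/\bar J)_{p+1}\le c_p^{\langle p\rangle}=c_{p+1}.$$
By Gotzmann's theorem, $\bar J$ is $p$-regular and $\dim(\bar S/\bar J)_i=i+1+a$ for $i\ge p$.

We claim that $J:z=J$. The kernel of $J/zJ\to\bar J$ is $N=z(J:z)/zJ$. The exact sequence
$$\operatorname{Tor}_1^{\bar S}(\bar J,K)\to N\otimes K\to (J/zJ)\otimes K$$
shows that $N$ is generated in degrees $\le p+1$. For $i\le p$ we have $(J:z)_i\subset (I_\Gamma)_i=J_i$, so $N$ vanishes in degrees $\le p+1$. Hence $N=0$.

The Hilbert function of $S/J$ therefore has first difference $i+1+a$ for $i\ge p$. So $J$ defines a scheme of dimension two and degree one. This scheme contains a plane; let $P\supset J$ be its ideal.

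The form $z$ is a nonzerodivisor on both $P/J$ and its quotient $(P+I_\Gamma)/I_\Gamma$. Reducing this surjection modulo $z$ gives
$$\Delta e(i)\le\Delta\dim (P/J)_i=\dim(\bar S/\bar J)_i-(i+1).$$
These are the stated bounds. ∎

## 3. Finding a hyperplane

**Lemma 5.** *Let $m\ge1$. If $H^1(\mathcal O_X(m))=0$ and $H^1(\mathcal I_X(m))\ne0$, then $X$ contains an $m$-critical scheme of length at most $md/2+1$.*

*Proof.* This is Sylvester's apolarity argument. Choose a nonzero functional $\mu$ on $H^0(\mathcal O_X(m))$ that kills the image of $S_m$.

Let $D$ consist of $a=\lfloor md/2\rfloor+1$ general smooth points of $X$. Put $L_1=\mathcal O_X(D)$ and $L_2=\mathcal O_X(m)(-D)$. If $g$ is the arithmetic genus, then
$$h^0(L_1)\ge\max\{1,a+1-g\}>\max\{0,md-a+1-g\}=h^0(L_2).$$
So some nonzero $s\in H^0(L_1)$ satisfies $\mu(sH^0(L_2))=0$.

The zero scheme $Z$ of $s$ has length $a$, and $sH^0(L_2)$ is the kernel of $H^0(\mathcal O_X(m))\to H^0(\mathcal O_Z(m))$. If $Z$ were $m$-normal, this kernel and the image of $S_m$ would span $H^0(\mathcal O_X(m))$, forcing $\mu=0$. Hence $Z$ contains an $m$-critical scheme. ∎

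The following proposition is the main step.

**Proposition 6.** *Let $m\ge2$. Suppose that real numbers $0<\sigma\le4$ and $\varepsilon\ge0$ satisfy*
$$d=\frac{\sigma(m+1)}2+\varepsilon,\qquad \Delta h_X(i)\ge\sigma i+\varepsilon\quad(1\le i\le m/2).\tag{1}$$
*Then every $m$-critical scheme $\Gamma\subset X$ of length $\gamma\le md/2+1$ lies in a hyperplane.*

*Proof.* Suppose that $\Gamma$ lies in no hyperplane. Put
$$k=\max\{2,\lceil\gamma/d\rceil\},\qquad u=kd-\gamma\ge0.$$
The bound on $\gamma$ and the assumption $m\geq2$ give $k-1\le m/2$.

The ideals $I_\Gamma$ and $I_X$ agree in degrees $\le k-1$. For $k=2$ this holds because $\Gamma$ is nondegenerate. For $k\ge3$ it follows from Bézout's theorem, since $(k-1)d<\gamma$. By (1),
$$h(j)=h_X(j)\ge1+\frac{\sigma j(j+1)}2+\varepsilon j\qquad(0\le j\le k-1).\tag{2}$$

**Step 1: $c_l\ge\sigma k/2$ for $k\le l\le m-k+1$.**

Suppose that $c_l<\sigma k/2$ for some $l$ in this range. Lemma 3(3) and inequality (2) give
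$$c_{m-k+2}+\dots+c_m\ge h(k-1)-1\ge (k-1)\frac{\sigma k}2 .$$
The sum has $k-1$ terms, so $c_i>c_l$ for some $i>l$. Let $p\ge l$ be the least index with $c_{p+1}>c_p$. Then
$$c_p\le c_{p-1}\le\dots\le c_l<2k\le2p.$$
Lemma 4 gives a plane, with ideal $P$, for which
$$\Delta e(i)\le c_l-l-1\qquad\text{for all } i\ge l.\tag{3}$$

Let $U\subset F_1$ be the image of $P_1/z$. For $i\ge1$ put $E_i=UF_{i-1}$, so that $\dim E_i=e(i)$.

We claim that $E_{m+1}$ is the whole ideal $UA$. Let $a\in E_{m+1}^\perp$. Then $aU\subset F_m^\perp=K\cdot 1$. If $aU\ne0$, then $a$ is a unit and $U=Ka^{-1}$. In that case $e(i)=h(i-1)$, so $\Delta e(p+1)=c_p$, contrary to Lemma 4. Hence $aU=0$, and $a\in(UA)^\perp$. The claim follows.

Now consider the pairing
$$F_{k-2}\times \big(UA/E_{m-k+2}\big)\to K,\qquad (f,b)\mapsto\lambda(fb).$$
It is well defined because $F_{k-2}E_{m-k+2}\subset F_m$.

Suppose that a form $f$ of degree $k-2$ represents an element of the left kernel. By nondegeneracy, $fU=0$ in $A$; that is, $f$ vanishes on the scheme residual to the plane in $\Gamma$. For any nonzero $x\in P_1$ we get
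$$xf\in (I_\Gamma)_{k-1}=(I_X)_{k-1}.$$
As $I_X$ is prime and contains no nonzero linear form, $f\in I_X$. So the left kernel is zero.

Using the claim and (3), we obtain
$$h(k-2)\le e(m+1)-e(m-k+2)\le (k-1)(c_l-l-1).$$
Together with (2) and $l\ge k$, this gives
$$c_l\ \ge\ k+1+\frac1{k-1}+\frac{\sigma(k-2)}2\ \ge\ \frac{\sigma k}{2},$$
because $k+1+\frac1{k-1}\ge4\ge\sigma$. This contradiction proves Step 1.

**Step 2: counting lengths.**

By Lemma 3(3),
$$\gamma\ge h(k-1)+h(m-k+1)=2h(k-1)+\sum_{l=k}^{m-k+1}c_l .$$
The sum has $m-2k+2\ge0$ terms. Apply (2) and $2(k-1)\ge k$ to get
$$\gamma\ \ge\ 2+k\Big(\frac{\sigma m}2+\varepsilon\Big)+\sum_{l=k}^{m-k+1}\Big(c_l-\frac{\sigma k}2\Big).\tag{4}$$
By Step 1, every term of the last sum is nonnegative.

If $2k\ge m+1$, then (4) gives
$$\gamma\ge2+\frac{m+1}{2}\Big(\frac{\sigma m}2+\varepsilon\Big)\ge 2+\frac{md}2,$$
contrary to hypothesis. So $k\le m/2$, and the term $l=k$ occurs in (4).

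Next, $\dim(I_\Gamma/I_X)_k\le u+1$. Otherwise some form of degree $k$, not vanishing on $X$, would vanish on $\Gamma$ and at $u+1$ further points of $X$. This contradicts Bézout's theorem, since $\gamma+u+1>kd$. Therefore
$$c_k=h(k)-h_X(k-1)\ge\Delta h_X(k)-u-1\ge\sigma k-u-1.$$
Since $\sigma m/2+\varepsilon=d-\sigma/2$, inequality (4) now yields
$$\gamma\ge 2+kd-\frac{\sigma k}2+\Big(\frac{\sigma k}2-u-1\Big)=\gamma+1,$$
a contradiction. ∎

## 4. Growth of the Hilbert function of a curve

This section supplies hypothesis (1). Estimates of the following kind are classical in characteristic zero [Ha, Ch. III]. We give a proof that works in every characteristic and degree.

**Lemma 7.** *Let $i\ge1$.*

1. *$\Delta h_X(i)\ge\min\{d,(r-1)i+1\}$.*
2. *If $r\in\{3,4\}$ and $X$ lies on no integral surface of degree $r-1$, then $\Delta h_X(i)\ge\min\{d-1,ri\}$.*

*Proof.* Let $K_0$ be the function field of the dual projective space. Let $H$ be the generic hyperplane over $K_0$, and put $Z=X_{K_0}\cap H$ and $\varphi=h_Z$. Then $\Delta h_X\ge\varphi$. Also $Z$ spans $H$, because $H^1(\mathcal I_X)=0$. So $\varphi(1)=r$.

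By Bertini's theorem, $Z$ has $d$ distinct geometric points. The triples $(x,y,H')$, with $x\neq y$ in $X$ and $H'$ a hyperplane through both, form a projective bundle over $(X\times X)\setminus\text{diagonal}$. This variety is irreducible, so the Galois group acts doubly transitively on the $d$ points (compare [Ra]). Hence $Z=\operatorname{Spec}L$, where $L/K_0$ is a field extension of degree $d$ with no proper intermediate field.

For nonzero $K_0$-subspaces $V,W\subset L$ we have
$$\dim VW\ge\min\{d,\dim V+\dim W-1\}.$$
This is a case of the linear Kneser theorem [HLX], and we recall its proof. Scale so that $1\in V$, and induct on $\dim V$. The case $\dim V=1$ is clear. If $\dim V\ge2$ and $VW\subset W$, then $W$ is a vector space over $K_0[V]=L$, so $W=L$. Otherwise choose $w\in W$ with $wV\not\subset W$, and put
$$V'=V\cap w^{-1}W,\qquad W'=W+wV.$$
Then $1\in V'\subsetneq V$ and $V'W'\subset VW$, and the sum of the dimensions is unchanged. The induction hypothesis applies.

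It follows that
$$\varphi(a+b)\ge\min\{d,\varphi(a)+\varphi(b)-1\}.\tag{5}$$
This proves part 1. It also proves part 2 when $d\le2r$. Assume from now on that $r\in\{3,4\}$ and $d>2r$.

If $r=3$ and $Z$ lies on no cubic of $H$, then $\varphi(1),\varphi(2),\varphi(3)$ equal $3,6,10$. If $r=4$ and $Z$ lies on no pencil of quadrics of $H$, then $\varphi(1)=4$ and $\varphi(2)\ge9$. In both cases (5) gives $\varphi(i)\ge\min\{d,ri\}$ for all $i$, as required.

In the remaining cases, $Z$ lies on a complete intersection curve $Y\subset H$ of degree $r$, defined over $K_0$. For $r=4$, note that the two quadrics have no common factor, since the integral scheme $Z$ lies on no plane.

The curve $Y$ has at most four geometric components, and the Galois group permutes them. Let $Y_1$ be a reduced component containing at least two points of $Z$. By double transitivity, the translates of the set $Y_1\cap Z$ form a $2$-design on $d\geq7$ points with at most four blocks. Fisher's inequality says that a $2$-design with proper blocks has at least as many blocks as points. So $Z\subset Y_1$. Thus $Y_1$ spans $H$ and has degree $r$ or $r-1$.

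*Case $\deg Y_1=r$.* Then $Y=Y_1$ is geometrically integral, and $h_Y(i)=ri$. Bézout's theorem gives $\varphi(i)=ri$ whenever $ri<d$. For the first $i$ with $ri\ge d$, inequality (5) gives $\varphi(i)\ge\min\{d,ri-1\}\ge d-1$. Since $\varphi$ is nondecreasing, part 2 follows.

*Case $\deg Y_1=r-1$.* If $(r-1)i\ge d$, use part 1. Otherwise every form in $(I_X)_i$ vanishes on $Y_1$, by Bézout's theorem.

Let $\Sigma\subset\mathbb P^r_K$ be an irreducible component of the common zero set of $(I_X)_i$ whose base change contains $Y_1$. The points of $Z$ lie over the generic point of $X$, so $X\subsetneq\Sigma$. Moreover $I_X$ and $I_\Sigma$ agree in degrees $\le i$.

If $\Sigma$ were a surface, its generic hyperplane section would be geometrically irreducible and generically reduced, by Bertini's theorem. Then $\deg\Sigma=\deg Y_1=r-1$, which is excluded. So either $\Sigma=\mathbb P^r$, or $r=4$ and $\Sigma$ is a hypersurface of degree at least two. Hence $\Delta h_X(i)=\Delta h_\Sigma(i)$ is at least $\binom{i+2}2\ge3i$ when $r=3$, and at least $(i+1)^2\ge4i$ when $r=4$. ∎

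The excluded surfaces are handled by a well-known computation.

**Lemma 8.** *Let $r\in\{3,4\}$ and $m\ge1$. Suppose that $X$ lies on an integral surface $\Sigma$ of degree $r-1$ and has no $(m+2)$-secant line. Then $H^1(\mathcal I_X(m))=0$.*

*Proof.* By the classification of surfaces of minimal degree [EH], $\Sigma$ is a cone over a rational normal curve or the smooth scroll $S(1,r-2)$. In both cases it is arithmetically Cohen–Macaulay.

If $\Sigma$ is a cone, its coordinate ring is $T[x]$, with $T$ normal of dimension two. Since $\operatorname{Cl}T[x]=\operatorname{Cl}T$, the divisorial ideal $I_X/I_\Sigma$ is isomorphic to the extension of a reflexive $T$-module. It therefore has depth three. Hence $S/I_X$ has depth two, and $H^1(\mathcal I_X(m))=0$.

If $\Sigma$ is smooth, let $\pi:\Sigma\to\mathbb P^1$ be a ruling with fibre $F$. Let $E$ be a line that is a section of $\pi$, and let $H$ be the hyperplane class. The divisor $D=mH-X$ satisfies $D\cdot F\ge-1$ and $D\cdot E\ge-1$, by the hypothesis on secant lines. Thus $R^1\pi_*\mathcal O(D)=0$, and
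$$\pi_*\mathcal O(D)=\bigoplus_{j=0}^{D\cdot F}\mathcal O_{\mathbb P^1}\big(D\cdot E+j(r-3)\big)$$
has no $H^1$. So $H^1(\mathcal O_\Sigma(D))=0$. The result follows from the sequence $0\to\mathcal I_\Sigma(m)\to\mathcal I_X(m)\to\mathcal O_\Sigma(D)\to0$. ∎

## 5. Proof of Theorem 1

The implications (a)⇒(b)⇒(d) are standard. Also (c)⇒(d), because a collinear scheme of length $n+1$ is not $n$-regular. We assume (d) and prove (c) and (a).

Since $d\ge r$, we have $n\ge2$. If $n=2$, then $d=r$. In that case $X$ is a rational normal curve and all four statements hold. So let $m=n-1\ge2$. For every $r\ge3$, the hypothesis $n\ge\nu$ implies
$$d\le 2m+r-2.\tag{6}$$

**Proof of (c).** This follows from [LPW], but Lemma 3 gives a short argument. We show that no $m$-critical scheme $\Gamma\subset X$ lies in a hyperplane.

Suppose that such a $\Gamma$, of length $\gamma$, spans a space of dimension $t\le r-1$. Some hyperplane contains $\Gamma$ and $r-1-t$ further points of $X$. By (6),
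$$\gamma\le d-(r-1-t)\le2m+t-1.$$

If $t\ge2$, Lemma 3(3) gives $c_m\ge c_1=t\ge2$. Macaulay's theorem then forces $c_l\ge2$ for all $1\le l\le m$. Since $c_0=c_{m+1}=1$, we get
$$\gamma\ge 2+t+2(m-1)=2m+t,$$
a contradiction.

So $\Gamma$ lies on a line. As it is not $m$-normal, its length is at least $m+2=n+1$. This contradicts (d), and (c) follows.

**Proof of (a).** By (c), a hyperplane section is $j$-normal for all $j\ge m$. Hence $H^1(\mathcal O_X(j-1))\to H^1(\mathcal O_X(j))$ is injective for $j\ge m$. Serre vanishing gives $H^1(\mathcal O_X(j))=0$ for all $j\ge m-1$. In particular, $H^2(\mathcal I_X(n-2))=0$.

The groups $H^i(\mathcal I_X(n-i))$ with $i\ge3$ vanish automatically. It remains to prove that $H^1(\mathcal I_X(m))=0$.

When $r\le4$, Lemma 8 allows us to assume that $X$ lies on no integral surface of degree $r-1$. Put
$$\varepsilon=\max\{0,r-4\},\qquad \sigma=\frac{2(d-\varepsilon)}{m+1}>0.$$
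The hypothesis $n\ge\nu$ says exactly that $\sigma\le\min\{r,4\}$.

We check (1). For $1\le i\le m/2$ we have $\sigma i+\varepsilon\le d-\sigma/2$. There are three cases.

* If $r\ge5$, then $\sigma i+\varepsilon\le4i+r-4\le(r-1)i+1$. Apply Lemma 7(1).
* If $r\le4$ and $\sigma\le2$, then $\varepsilon=0$ and $\sigma i\le(r-1)i$. Apply Lemma 7(1).
* If $r\le4$ and $\sigma>2$, then $\varepsilon=0$ and $\sigma i\le\min\{d-1,ri\}$. Apply Lemma 7(2).

So (1) holds. If $H^1(\mathcal I_X(m))\ne0$, Lemma 5 gives an $m$-critical scheme in $X$ of length at most $md/2+1$. By Proposition 6, it lies in a hyperplane. This contradicts (c). ∎

## 6. Proof of Theorem 2

Put $m=n-1\geq1$. Let $X$ be a smooth rational curve of degree $d$. If $X$ is $n$-regular, every subscheme of $X$ of length at most $md+1$ is $m$-normal. Hence $X$ is not $n$-regular if it meets a rational normal curve of degree $y<d$ in length at least $ym+2$.

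### The case $r=3$

Here $n\ge4$ and $3m+2\le2d-2$. Identify $\mathbb P^3$ with the space of binary cubics, and let $T$ be the twisted cubic of perfect cubes. Put $q=d-2$, and let $X$ be parametrized by
$$f_t(x)=(x-t)^2(x-t^q).$$
The four coefficients are linearly independent polynomials in $t$, and they define a map of degree $d$. The symmetry $(x,t)\mapsto(1/x,1/t)$ reduces all checks at $t=\infty$ to $t=0$.

The map is injective, since $t$ is the repeated root of $f_t$. It is an immersion, since
$$\partial_tf_t=-(x-t)\big(2(x-t^q)+qt^{q-1}(x-t)\big)$$
is never the zero polynomial.

At each of the $d-1$ fixed points of $t\mapsto t^q$ on $\mathbb P^1$, the curve $X$ meets $T$. The formula for $\partial_tf_t$ shows that the two curves are tangent there. So $X\cap T$ has length at least $2d-2$, and $X$ is not $n$-regular.

A $5$-secant line would lie on the discriminant quartic, which contains $X$. By Bertini's theorem, every line on this quartic consists of the cubics with a fixed double root $p$. Such a line meets $X$ only at $t=p$. One of its equations restricts to
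$$\partial_xf_t(p)=(p-t)(3p-t-2t^q),$$
which vanishes to order at most two at $t=p$. So $X$ has no $5$-secant line.

### The case $r=4$

Here $n\ge3$ and $2m+2\le d-1$. Choose distinct $t_0,\dots,t_{d-1}\in K$. Put $\tau_i=t_i$ for $1\le i\le d-2$, and $\tau_{d-1}=t_0$.

Let $g=\prod_{i=1}^{d-1}(t-t_i)$. For $j=0,1,2$, let $f_j$ be the polynomial of degree $\le d-2$ with $f_j(t_i)=\tau_i^j$ for $1\le i\le d-1$. Let $X$ be the image of
$$(f_0:f_1:f_2:g:tg).$$
Away from $t_1,\dots,t_{d-1}$, the last two coordinates recover $t$. These $d-1$ points are simple zeros of $g$, and they map to distinct points of a smooth conic in the plane $\Pi=\{x_3=x_4=0\}$. So $X$ is a smooth nondegenerate curve of degree $d$, and it is not $n$-regular.

A line in $\Pi$ meets $X$ in length at most two. So does any other line that meets $\Pi$. Indeed, it lies in a hyperplane $H\supset\Pi$, and $X\cap\Pi$ has colength one in $X\cap H$.

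Suppose that a $4$-secant line is disjoint from $\Pi$. Projection from it onto $\Pi$ gives a map $(\phi_0:\phi_1:\phi_2)$ of degree $\le d-4$ sending $t_i$ to $(1:\tau_i:\tau_i^2)$. The polynomial $\phi_1-t\phi_0$ has degree $\le d-3$ and at least $d-2$ roots, so it is zero. Evaluating at $t_{d-1}$ gives $t_0=t_{d-1}$, a contradiction. So $X$ has no $4$-secant line.

### The case $r\ge5$

Here $n\ge2$ and $2m+2\le d-r+3$. On the scroll $S(2,r-3)$, with hyperplane class $H$ and ruling $F$, take a smooth irreducible curve
$$X\in|H+(d-r+1)F|.$$
It is rational and nondegenerate of degree $d$. It meets a directrix conic in length $d-r+3$, so it is not $n$-regular.

The scroll is cut out by quadrics, so any trisecant line of $X$ lies on it. Its only lines are the rulings, and each meets $X$ once. So $X$ has no trisecant line. ∎
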